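\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dP}{\mathrm d_{\mathrm P}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof#1.}}

\begin{document}

\title{\bf A Power-Law Rate for the Full Scaling Limit of\\ Two-Dimensional Critical Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the set of all interfaces of critical site percolation on the triangular lattice converges to its scaling limit, $CLE_6$, at a power-law rate. At mesh $\delta$ the two can be coupled so that, outside an event of probability $C\delta^c$, all loops of diameter larger than $C\delta^c$ are matched one-to-one within uniform distance $C\delta^c$. The constants are the same for all simply connected subdomains of the unit disc, with no assumption on the boundary, and the result also holds in the plane. As an application, the one-arm probability is shown to be $An^{-5/48}(1+O(n^{-c}))$. We do not find the best exponent $c$, but we show that the rate $O(\delta)$ is false. The main body of the paper assumes a uniform rate for a single exploration path, which is proved in an appendix.
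\end{abstract}

\section{Introduction and Motivation}

A lattice model at its critical point is expected to look, at large distances, like a conformally invariant continuum model. It is also expected that the traces left by the lattice, the corrections to scaling, die out as powers of the lattice spacing. This second expectation is what turns a critical exponent, which determines a probability only up to a factor $n^{o(1)}$, into a true asymptotic formula.

For site percolation on the triangular lattice the first expectation is a theorem. Smirnov \cite{Sm} proved Cardy's formula and identified the limit of one interface with Schramm's $SLE_6$ \cite{Sch1}. Camia and Newman \cite{CN} proved that the set of all interfaces converges to a conformally invariant process of nonsimple loops, now known as the nested conformal loop ensemble $CLE_6$ \cite{Sh}. Recent preprints announce the corresponding limit for bond percolation on the square lattice \cite{OA1} and Cardy's formula for Voronoi percolation \cite{OA2}. These are qualitative statements.

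Rates of convergence, which Schramm asked for in \cite{Sch3}, are known for parts of the picture. Binder, Chayes and Lei \cite{BCL} and Mendelson, Nachmias and Watson \cite{MNW} obtained a power law for crossing probabilities. Binder and Richards \cite{BR}, building on \cite{BJK,JV}, obtained one for a single exploration path, up to a stopping time. From this, Du, Gao, Li and Zhuang \cite{DGLZ} derived sharp asymptotics for half-plane and polychromatic arm probabilities. They left open the one-arm probability in the plane, the remaining case of Problem~3.1 of \cite{Sch3}, explaining that it calls for a rate for the radial exploration or for the whole loop ensemble, and that such a rate seemed out of reach.

In this paper we prove a power law for the whole loop ensemble. We obtain it first in conformal coordinates (Theorem~\ref{conf}) and then in the Euclidean metric (Theorem~\ref{eucl}), in both cases uniformly over simply connected domains. The rate in the plane and the one-arm asymptotics follow. Our exponent is small and we do not compute it. The statement one would most like is that, in the disc, the distance to the limit is $\delta^{1-o(1)}$. We neither prove nor disprove this; Theorem~\ref{lower} shows that the distance is at least $c\delta\sqrt{\log(1/\delta)}$.

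The rest of the paper is organized as follows. Section~\ref{defs} contains definitions. Sections~\ref{cont} and~\ref{latt} recall the continuum and discrete constructions of \cite{CN} in a form suited to our purpose. The results are stated in Section~\ref{main} and proved in Section~\ref{proofs}, assuming a statement (S$^+$) about a single path. Appendix~\ref{appA} proves (S$^+$), and Appendix~\ref{appB} collects estimates for conformal maps.

We remark that simply iterating the rate for one path does not work. An error $\eta$ in a domain is only known to cause an error $\eta^c$ in the next path, and the number of generations grows with the resolution. We avoid this loss by coupling each lattice path with an $SLE_6$ in the \emph{same} lattice domain, and then carrying that $SLE_6$ into the continuum construction by a conformal map. The errors then merely add up, provided that the continuum domains of all generations have a common H\"older modulus. This is supplied by a supermartingale (Lemma~\ref{super}), which is the main new ingredient. For a single $SLE$ the H\"older property goes back to Rohde and Schramm \cite{RS}, and its link with exponential integrability of the hyperbolic distance to Smith and Stegenga \cite{SS}.

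\section{Preliminary Definitions}\label{defs}

We write $\D$ for the unit disc, $\mathbb H$ for the upper half-plane, $B(x,r)$ for a ball and $A(x;r,R)$ for an annulus. The letters $c,C$ denote positive universal constants that may change from line to line.

Small parameters lie in $(0,1/2]$, and $x\ll y$ means that $x\le y^K$ for a sufficiently large universal $K$, which may depend on earlier choices. An auxiliary parameter is always taken to be a fixed power of the previous ones. Thus every estimate below is polynomial. We ignore rounding errors of the size of the mesh when they are much smaller than all the scales in use.

\subsection{The Space of Loops}

Curves and loops are oriented and taken up to increasing reparametrization, with the uniform metric $\mathrm d$. A {\bf collection} is a countable family of nontrivial loops of which, for each $\eps>0$, finitely many have diameter larger than $\eps$. The distance between two collections is the infimum of those $\eps$ for which there is a bijection between subfamilies that moves each loop by at most $\eps$ and leaves out only loops of diameter at most $2\eps$. This matching metric (compare \cite{BH}) is complete and separable. Once trivial loops are added at all points, it dominates the Hausdorff metric of \cite{CN} up to a factor $2$.

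We denote by $\dP$ the corresponding Prohorov distance between laws. By Strassen's theorem, it is the infimum of those $\eps$ for which some coupling keeps the collections within $\eps$ with probability at least $1-\eps$. In the whole plane we use the spherical metric in place of the Euclidean one.

\subsection{Chordal $SLE_6$}

Let $\partial_tg_t=2/(g_t-W_t)$ be the Loewner chain in $\mathbb H$ driven by $W$, and put $f_t(z)=g_t^{-1}(W_t+z)$. Chordal $SLE_6$ corresponds to $W=\sqrt6B$, with $B$ a Brownian motion. It is generated by a continuous curve \cite{RS} and is defined in other domains by conformal mapping. We use two standard estimates (see \cite{RS} and \cite[Lemma~2.3 and Proposition~A.1]{JV}).
\begin{itemize}
\item[(L1)] If $|W-\tilde W|\le\eta$ on $[0,1]$, then $|f_t(z)-\tilde f_t(z)|\le C\eta/\operatorname{Im}z$ for $t\le1$ and $\operatorname{Im}z\le1$.
\item[(L2)] For $SLE_6$, with probability at least $1-Cy^c$, we have $v|f_t'(iv)|\le Cv^c$ for all $t\le1$ and $v\le y$.
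\end{itemize}

\section{Construction of the Continuum Loops}\label{cont}

A {\bf cell} is a Jordan domain $V$ with a type, which is blue, yellow or Dobrushin. A Dobrushin cell carries two marked boundary points $a,b$. Let $\psi_V:\D\to V$ be a conformal map for which $\rad(V):=|\psi_V'(0)|$ is maximal, ties being broken by a fixed rule. In a blue or yellow cell we set $a=\psi_V(-1)$ and $b=\psi_V(1)$.

A {\bf step} in $V$ consists in running an $SLE_6$ curve $\gamma$ from $a$ to $b$. The components of $V\setminus\gamma$ are Jordan domains \cite{CN}, called {\bf daughters}. Those to the left of $\gamma$ are declared yellow and those to the right blue, with one exception. Suppose that $V$ is blue, and let $L$ be the boundary arc to the left of $\gamma$. Each excursion of $\gamma$ away from $L$, say from $p$ to $q$, cuts off a daughter whose boundary contains the arc of $L$ between $p$ and $q$. This daughter is a Dobrushin cell with $a=q$ and $b=p$. The excursion, followed by the curve later run in this daughter, is a loop. In a yellow cell the same rule applies with left and right exchanged.

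Start with the blue cell $\D$ and perform independent steps in all cells, one generation after another. Let $P_\D$ be the law of the resulting loops. This is the construction of \cite{CN}, except for the order of the steps and the choice of endpoints. Since Theorem~\ref{conf} shows that $P_\D$ is the scaling limit, it is the same process.

\section{Lattices and Paths}\label{latt}

Let $\delta\mathcal T$ be the triangular lattice of side $\delta$. A {\bf lattice domain} is a Jordan domain bounded by a cycle of $\delta\mathcal T$. The sites inside it are {\bf free}: they are blue or yellow with probability $1/2$, independently. Interfaces are the dual paths that separate the colors, oriented with yellow on the left. An interface {\bf meets} a site if it crosses an edge incident to that site. It {\bf touches} a boundary arc if it meets a site of that arc.

A {\bf lattice cell} is a lattice domain whose boundary sites are all blue, are all yellow, or form one arc of each color. In the last, Dobrushin, case the midpoints $a,b$ of the two bichromatic boundary edges are joined by an interface, the {\bf exploration path}. In a blue cell $U$ all interfaces are loops, and we denote their law by $P_U^\delta$.

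For a bounded simply connected domain $D$, let $D^\delta$ be what remains after removing all closed triangles that intersect $\partial D$. Its components are lattice domains. When $D$ is not given as a lattice cell, $P_D^\delta$ denotes the law of the loops obtained by coloring all sites outside $D^\delta$ blue.

Given a conformal map $\varphi:\D\to D$, we set
\[
\mu=\delta/|\varphi'(0)|.
\]
Working in {\bf disc coordinates} means pulling everything back by $\varphi$. By (B2) of Appendix~\ref{appB}, triangles then have diameter at most $C\sqrt\mu$. An {\bf arm} in $A(x;r,R)$ is a monochromatic path in $D$ whose preimage crosses that annulus. In a lattice domain, arms consist of free sites.

\subsection{The Discrete Construction}

A step in a Dobrushin lattice cell reveals the exploration path. The daughters are the components left after removing the closed triangles that the path visits. They are lattice cells, yellow on the left and blue on the right, and their free sites are still independent.

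In a blue cell, we choose two boundary midpoints $a,b$, pretend that the left arc $L$ is yellow, and do the same. The {\bf excursions} of the path, between successive touches of $L$, are pieces of true interfaces. Consider an excursion between touches at sites $p\neq q$. The yellow sites along it and the arc of $L$ from $p$ to $q$ enclose a daughter that is Dobrushin for the true colors. The exploration path of this daughter completes the excursion to a loop. (The same holds if $p=q$, unless the loop closes at once.) The other daughters are yellow on the left and blue on the right, apart from blue ones cut off by a single edge joining two sites of $L$. Every loop of the cell either contains an excursion or lies in one daughter. Yellow cells are treated symmetrically.

However the endpoints are chosen, these steps only uncover loops of the given percolation configuration.

\section{Main Results}\label{main}

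The following quantitative and uniform version of statement (S) of \cite{CN} is proved in Appendix~\ref{appA}.
\begin{itemize}
\item[(S$^+$)] Let $\gamma$ be the exploration path of a Dobrushin lattice cell, in disc coordinates in which $a=-1$ and $b=1$. If $\mu\ll\eta$, then $\gamma$ can be coupled with an $SLE_6$ curve $\tilde\gamma$ in $(\D,-1,1)$ so that $\mathrm d(\gamma,\tilde\gamma)\le\eta$ with probability at least $1-\eta$.
\end{itemize}

\subsection{Preliminary Results}

The first four lemmas do not depend on (S$^+$). The first is a version of the conformal invariance of crossing estimates found by Kemppainen and Smirnov \cite{KeS}.

\begin{lemma}\label{onearm}
Let $\varphi:\D\to D$ be conformal, with $D$ bounded. For $x\in\overline\D$ and $\mu^{1/3}\le r<R\le1$, the probability of an arm in $A(x;r,R)$ is at most $C(r/R)^c$.
\end{lemma}

\begin{lemma}\label{arms}
In a lattice domain, if $\mu\ll r\ll R$, the following hold with probability at least $1-R$.
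\begin{itemize}
\item[(a)] No annulus $A(x;r,R/10)$ with $|x|\le1-R$ contains six disjoint arms that are not all of the same color.
\item[(b)] No annulus $A(x;r,R)$ with $|x|=1$ contains three disjoint arms of alternating colors.
\end{itemize}
\end{lemma}

\begin{lemma}\label{regular}
Let $\gamma$ be as in {\rm(S$^+$)} and let $\mu\ll r\ll R$. The following hold with probability at least $1-R$.
\begin{itemize}
\item[\rm(R1)] Every crosscut of a daughter that has diameter at most $r$ cuts off a part of diameter at most $R$.
\item[\rm(R2)] If a crosscut of $\D\setminus\gamma[0,t]$ has diameter at most $r$ and separates $\gamma(t)$ from $1$, then it is within $R$ of one of these two points.
\item[\rm(R3)] If $\gamma(t)$ is within $r$ of one of the two boundary arcs, then $\gamma$ touches that arc at a time $t'$ such that $\diam\gamma[t,t']\le R$. (Here $t'$ may precede $t$.)
\item[\rm(R4)] If $\gamma(s)$ and $\gamma(t)$ are within $r$ of the same point of $\partial\D$, then $\diam\gamma[s,t]\le R$.
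\end{itemize}
The same is true of {\rm(R3)} and {\rm(R4)} for $SLE_6$ in $(\D,-1,1)$.
\end{lemma}

The next lemma controls all generations of the continuum construction at once. For $z,z'\in V$, with images $w,w'$ under a conformal map onto $\mathbb H$, put
\[
Q_V(z,z')=\frac{|w-\overline{w'}|^2}{4\operatorname{Im}w\operatorname{Im}w'},\qquad
I(V)=\iint_{V\times V}Q_V(z,z')^\tau\,d^2z\,d^2z'.
\]
Thus $Q_V$ is the square of the hyperbolic cosine of half the hyperbolic distance. Note that $I(\D)<\infty$ for $\tau<1$.

\begin{lemma}\label{super}
There is $\tau\in(0,1)$ such that the daughters $V'$ of any continuum cell $V$ satisfy
\begin{equation}\label{drop}
\E\sum_{V'}I(V')\le I(V)-c\rad(V)^4\,\mathbf 1_{\{V\text{ is blue or yellow}\}}.
\end{equation}
Moreover, every conformal map $\chi:\D\to V$ satisfies
\begin{equation}\label{hold1}
|\chi(w)-\chi(w')|\le C\,I(V)^{1/2}|\chi'(0)|^{-1}|w-w'|^{\tau/2},
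\end{equation}
and
\begin{equation}\label{hold2}
|\psi_V(w)-\psi_V(w')|\le CI(V)^{1/4}|w-w'|^{\tau/4},\qquad \diam V\le C\rad(V)^{1/2}I(V)^{1/8}.
\end{equation}
\end{lemma}

The last lemma compares one lattice step with one continuum step.

\begin{lemma}\label{step}
There is $K_0$ with the following property. Consider a lattice cell in disc coordinates, with $\mu\ll\eps$ and $\eps$ small. If the cell is Dobrushin, assume that $|a-b|\ge\eps^{K_0}$. Otherwise let $a=-1$, $b=1$, and use the nearest boundary midpoints for the lattice step. This step can be coupled with the continuum step of the same type in $(\D,a,b)$ so that the following hold with probability at least $1-\eps$.
\begin{itemize}
\item[(i)] The two curves are at distance at most $\eps$.
\item[(ii)] There is a type-preserving bijection $\tilde V\mapsto V$ between a family of continuum daughters and a family of lattice daughters. For each pair there is a conformal map $h:\tilde V\to V$ that respects marked points and satisfies $|h-\id|\le\eps$.
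\item[(iii)] Unmatched daughters, and excursions without a matched daughter, have diameter less than $\eps$.
\item[(iv)] A matched Dobrushin pair is cut off by excursions at distance at most $\eps$. Both arcs between the marked points of $\tilde V$ have harmonic measure at least $\eps^{K_0}$ from every point of $\tilde V$ at distance at least $\eps$ from $\partial\tilde V$.
\end{itemize}
\end{lemma}

\subsection{The Main Theorems}

As in \cite{CN}, $f*P$ denotes the image of a law $P$ under a map $f$.

\begin{theorem}\label{conf}
For every blue lattice cell $U$ of mesh $\delta$ and every conformal map $\varphi:\D\to U$,
\[
\dP\big(\varphi^{-1}*P_U^\delta,\,P_\D\big)\le C\big(\delta/|\varphi'(0)|\big)^c .
\]
\end{theorem}

If $\varphi$ is H\"older continuous, this gives a Euclidean rate at once. In fact no regularity is needed.

\begin{theorem}\label{eucl}
For every simply connected domain $D\subset\D$ there is a law $P_D$ such that, for all $\delta>0$,
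\[
\dP(P_D^\delta,P_D)\le C\delta^c ,
\]
where $c$ and $C$ do not depend on $D$. If $D$ is a Jordan domain, then $P_D=\varphi*P_\D$ for any conformal map $\varphi:\D\to D$.
\end{theorem}

\begin{corollary}\label{plane}
The law of all interfaces of critical percolation on $\delta\mathcal T$ is within Prohorov distance $C\delta^c$ of its scaling limit in the plane.
\end{corollary}

\begin{corollary}\label{sharp}
Let $\pi(n)$ be the probability that a blue path of $\mathcal T$ joins the origin to distance $n$. There is $A\in(0,\infty)$ such that $\pi(n)=An^{-5/48}(1+O(n^{-c}))$.
\end{corollary}

Finally, the bound in Theorem~\ref{eucl} cannot be improved to $C\delta$.

\begin{theorem}\label{lower}
For small $\delta$, $\dP(P_\D^\delta,P_\D)\ge c\,\delta\sqrt{\log(1/\delta)}$.
\end{theorem}

\section{Proofs}\label{proofs}

We use the Russo--Seymour--Welsh (RSW), Harris and BK inequalities, and the conformal estimates (B1)--(B3) of Appendix~\ref{appB}.

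We also use the following observation. The interface arcs that cross a half-annulus cut it into sectors of alternating colors. A sector between two crossings contains an arm of its color. So does an outermost sector, if the adjacent crossing meets no boundary site. Hence:
\begin{itemize}
\item[(O)] In a half-annulus, $k$ crossings give $k-1$ disjoint arms of alternating colors, and two crossings that meet no boundary site give three. In a full annulus, six crossings give six arms, not all of one color.
\end{itemize}

\pf{ of Lemma~\ref{onearm}} Fix a large $M$, and let $t\ge\mu^{1/3}$ with $Mt\le1/2$. The circles about $x$ with radii in $(t,Mt)$ meet $\D$ in a family of curves of extremal length at most $2\pi/\log M$. Let $m$ be the infimum of the lengths of their images under $\varphi$.

Let $\beta\subset D$ be a path of diameter $\ell$ whose preimage crosses $A(x;t,Mt)$. Each image curve meets $\beta$, so it has length at least $m$ inside a ball of radius $\ell+m$ centered on $\beta$. Therefore $m^2/(\pi(\ell+m)^2)\le2\pi/\log M$. Also, $\ell\ge cM^2\delta$ by (B2). So $\beta$ meets a deterministic curve of length at most $2m$ and has diameter at least $c\sqrt{\log M}\max(m,\delta)$. For large $M$, by RSW, a monochromatic path of this kind exists with probability at most $1/2$. The annuli $A(x;M^{2k}r,M^{2k+1}r)$ involve disjoint sets of sites, and the lemma follows. \qed

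\pf{ of Lemma~\ref{arms}} (a) By (B1), a multiple of $\varphi$ is bi-Lipschitz on $B(x,R/2)$ with universal constants. The Euclidean six-arm bound $C(r/R)^{2+c}$ \cite{KSZ,No} thus applies, and we sum it over $O(r^{-2})$ centers.

(b) Cover $\partial\D$ by $O(1/R)$ arcs $J$ of length $R/M$, with $M$ a large constant. Let $x_0$ be the center of $J$ and $H=\D\cap B(x_0,R/2)$. From each dual edge $e$ entering $H$, follow the interface through $e$, if there is one, until it leaves $H$ or meets a boundary site. Call $e$ \emph{long} if the interface reaches $B(x_0,2R/M)$. By (O), Lemma~\ref{onearm} and BK, the expected number of long edges is bounded.

Suppose that there are three alternating arms at $x\in J$. Between the first two runs an interface, started from some $e$, that reaches $B(x,2r)$ without meeting a boundary site. Pause it when it first comes within $2r$ of $J$, at a point $y$, and let $r'=\sqrt{rR}$. There are two cases.

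If $|x-y|\le2r'$, the third arm crosses $A(y;3r',R/4)$ and uses no site revealed so far.

Otherwise the interface goes on to leave $B(y,r')$ before it meets a boundary site. Its past, together with the shortest segment from $y$ to $J$, divides $H$ into two parts. One part contains the revealed yellow sites and the other the revealed blue sites. After its last visit to the segment, the interface crosses $A(y;3r,r')$ within one part. The sites of the other color along this crossing form an unrevealed arm.

Given the exploration from $e$ up to $y$, both cases have probability at most $C(r/R)^c$ by Lemma~\ref{onearm}. Summing over $e$ and $J$ gives $CR^{-1}(r/R)^c\le R/2$. \qed

\pf{ of Lemma~\ref{regular}} Choose $r\ll r'\ll r''\ll R$. By the previous lemmas we may assume that there are no six arms as in (a) in $A(x;2r,r'/10)$ for $|x|\le1-r'$, no three alternating arms in $A(x;3r',r'')$ for $|x|=1$, and no arm in $A(\pm1;3r'',R/4)$.

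We prove (R3) and (R4) with $3r'$ in place of $r$. Let $x\in\partial\D$ be the point approached. If $x$ is within $2r''$ of $\pm1$, a failure of either property gives two crossings of $A(\pm1;3r'',R/4)$. Otherwise a failure of (R4) gives four crossings of $A(x;3r',r'')$, and a failure of (R3) gives two crossings that meet no boundary site. All of these are excluded by (O).

Suppose that a crosscut $X$ violates (R1). If $X$ is within $r'$ of $\partial\D$, consider the half-ball of radius $r''$ about the nearest boundary point. Otherwise consider the ball of radius $r'/10$ about a point of $X$. The daughter contains a simple path $\beta$ that crosses $X$ once and divides this region into two pieces, each containing one endpoint of $X$. In a piece that does not reach $\partial\D$, that endpoint lies on a visited triangle. So $\gamma$ crosses the annulus twice within the piece, and the argument of (O) gives three alternating arms there. There is one such piece in the first case and there are two in the second. Both cases are excluded.

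Suppose that $X$ violates (R2). Note that $\gamma$ crosses $X$ after time $t$. If $X$ is within $r'$ of $\partial\D$, it has an endpoint on $\gamma[0,t]$, since otherwise it would cut off a small part of $\D$ containing $\gamma(t)$ or $1$. This contradicts (R4). If not, both endpoints of $X$ are on $\gamma[0,t]$. The arc of $\gamma$ between them forms with $X$ a closed curve that surrounds $\gamma(t)$ or $1$, so this arc is not contained in the ball of radius $r'/10$. Hence $\gamma$ makes three separate passages near $X$, which gives six crossings.

The claim for $SLE_6$ follows by letting $\delta\to0$ in a fixed equilateral triangle, where $\gamma$ converges in law to $SLE_6$ in the uniform metric \cite{Sm,CN}. \qed

\pf{ of Lemma~\ref{super}} Map $(V,a,b)$ to $(\mathbb H,0,\infty)$ and fix $z\ne z'$. Let $w_t,w_t'$ be their images under $g_t-W_t$, up to the first time $T$ at which one of them is swallowed. Let $Q_t$ be the corresponding value of $Q$. Since $dw=(2/w)\,dt-\sqrt6\,dB$, and likewise for $w'$,
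\[
d\log Q_t=2\Big|\frac1w-\frac1{w'}\Big|^2dt .
\]
The ratio $\xi=w'/w$ stays in $\mathbb C\setminus(-\infty,0]$, avoids $1$, and satisfies
\[
d\xi=\frac{(1-\xi)(2-4\xi)}{\xi w^2}\,dt-\sqrt6\,\frac{1-\xi}{w}\,dB .
\]
The function $\Phi(\xi)=\int_1^\xi u^{-2/3}(u-1)^{-2/3}du$ maps $\mathbb H$ onto an equilateral triangle with a vertex at $0$. By reflection, its continuations around $\xi=1$ fill a regular hexagon centered at $0$, whose vertices correspond to $\xi=0$ and $\xi=\infty$. Let $Z_t=\Phi(\xi_t)$, continued along the path. By It\^o's formula $dZ=\sigma\,dB$, with no drift, and
\[
|\sigma|^2dt=3|\xi|^{2/3}|\xi-1|^{-4/3}\,d\log Q_t\ \ge\ c\,\Delta(Z)^2\,d\log Q_t .
\]
Here $\Delta$ is the distance to the nearest vertex, which is comparable to $\min(|\xi|,|\xi|^{-1})^{1/3}$.

Let $l_1,\dots,l_6$ be the distances to the lines containing the sides, normalized by $l_i(0)=1$, and let $\Psi=(l_1\cdots l_6)^{1/12}$. Pairing opposite sides shows that $\Psi\le1$, with equality only at $0$. For a unit vector $e$, put $\lambda_i=\partial_el_i/l_i$. Then
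\[
\partial_e^2\Psi=\Psi\Big[\tfrac1{144}\Big(\sum\lambda_i\Big)^2-\tfrac1{12}\sum\lambda_i^2\Big]\le-\tfrac1{24}\Psi\sum\lambda_i^2\le-c\,\Psi\Delta^{-2},
\]
because the two sides at the nearest vertex are not parallel and have $l_i\le C\Delta$. Hence, for a small universal $\tau$, the process $Q_t^\tau\Psi(Z_t)$ is a nonnegative local supermartingale on $[0,T)$.

Suppose that $z$ and $z'$ end up in the same daughter $V'$. Then they are swallowed together, and $Q_t\to Q_{V'}(z,z')<\infty$ as $t\uparrow T$, by kernel convergence. In particular $|w_t-w_t'|/\operatorname{Im}w_t$ stays bounded. Since $\arg w_t$ tends to $0$ or $\pi$ almost surely \cite{Sch2}, we get $\xi_t\to1$, and so $\Psi(Z_t)\to1$. By Fatou's lemma,
\[
\E\big[Q_{V'}(z,z')^\tau;\ z,z'\text{ lie in the same daughter }V'\big]\le Q_V(z,z')^\tau\,\Psi(Z_0).
\]
Now integrate over $z$ and $z'$. In a blue or yellow cell, $\Psi(Z_0)\le1-c$ when $z\in\psi_V(B(-\frac12,\frac1{10}))$ and $z'\in\psi_V(B(\frac12,\frac1{10}))$. These sets have area at least $c\rad(V)^2$, and $Q_V\ge1$. This proves (\ref{drop}).

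Let $s=1-|w|$. On the product of the hyperbolic unit balls about $\chi(0)$ and $\chi(w)$ we have $Q_V\ge c/s$. Estimating their areas by (B1) gives
\[
\big(s|\chi'(w)|\big)^2|\chi'(0)|^2\le CI(V)s^\tau ,
\]
and (\ref{hold1}) follows by integration. For $\chi=\psi_V$, maximality also gives $s|\psi_V'(w)|\le\rad(V)$. Therefore $s|\psi_V'(w)|$ is at most $CI(V)^{1/4}s^{\tau/4}$, and also at most $C\rad(V)^{1/2}I(V)^{1/8}s^{\tau/8}$. Integrating these bounds gives (\ref{hold2}). \qed

\pf{ of Lemma~\ref{step}} After a M\"obius map we may assume that the lattice path runs exactly from $-1$ to $1$. For a blue or yellow cell this map is within $C\sqrt\mu$ of the identity. For a Dobrushin cell it distorts distances by at most a power of $\eps$, and we replace $\eps$ by a higher power. This does not affect $K_0$, because Dobrushin cells have no Dobrushin daughters. We treat a blue cell; the yellow case is symmetric and the Dobrushin case is simpler.

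Let $R_0=\eps/1000$, and choose
\[
R_0\gg r_0\gg\rho\gg R_1\gg r_1\gg R_2\gg r_2\gg\eta\gg\mu .
\]
With probability at least $1-\eps$, the curves $\gamma$ and $\tilde\gamma$ are within $\eta$ in a common parametrization, Lemma~\ref{regular} applies to them for each pair $(r_j,R_j)$, and all continuum daughters have $I\le\eps^{-2}$. We work on this event, which already gives (i).

\emph{Daughters.} Let $\tilde V$ be a continuum daughter of diameter at least $r_0^2$, and let $\chi=\psi_{\tilde V}$. By (\ref{hold2}), $|\chi'(0)|\ge\rho$, and $\chi$ is $(\tau/4)$-H\"older with constant $1/\rho$. Let $V$ be the lattice daughter containing $\chi(0)$. The closeness of the curves and (R1) are the hypotheses of Lemma~\ref{rado}. So there is a conformal map $h:\tilde V\to V$ with $|h-\id|\le2R_2$. We call $V$ the partner of $\tilde V$.

The partner $V$ lies within $2R_2$ of $\tilde V$, so it does not contain the center of any other such daughter. Hence partners are distinct. Conversely, let $V$ be a lattice daughter of diameter at least $\eps$. Apply (B3) at a middle point of a geodesic joining two distant points of $V$. By (R1), $V$ contains a ball of radius $cr_0$. The center of this ball lies at depth at least $cr_0/2$ in a continuum daughter $\tilde V$, and so it belongs to $h(\tilde V)$. Thus $V$ is a partner.

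\emph{Excursions.} Consider an excursion of either curve of diameter at least $\eps/10$, and a time in it that is separated from both ends by arcs of diameter at least $\eps/30$. Whenever one curve touches $L$, (R3) shows that the other touches $L$ after or before an arc of diameter at most $R_1$. So the other curve has an excursion containing the chosen time, and the two excursions are within $2R_1$ of each other. This matches all such excursions.

Let $p,q$ be the endpoints of a matched continuum excursion. By (R4), $|p-q|\ge r_0$. Let $\tilde V$ and $V$ be the daughters cut off by the two excursions, and let $p_1$ be the point of the arc $pq$ at distance $5R_1$ from $p$. Neither curve touches $L$ within $2R_1$ of $p_1$. By (R3), neither comes within $r_1$ of $p_1$. So $x=(1-r_1/4)p_1$ lies at depth at least $r_1/8$ in both $\tilde V$ and $V$, and $V$ is the partner of $\tilde V$.

Let $p'$ be the marked point of $V$ near $p$. The points $p$ and $p'$ are joined to $x$ by paths of diameter at most $CR_1$, in $\tilde V$ and in $V$ respectively. Also $|h^{-1}(x)-x|\le2R_2$. By (B2), the points $\chi^{-1}(p)$ and $(h\circ\chi)^{-1}(p')$ are within $C(R_1/\rho)^{1/2}$. The same holds at $q$. Moreover, $\chi^{-1}(p)$ and $\chi^{-1}(q)$ are at least $(\rho r_0)^{4/\tau}$ apart. We can therefore replace $h$ by $h\circ\chi\circ m\circ\chi^{-1}$, with $m$ a M\"obius map within $R_1^{1/4}$ of the identity, so that it respects the marked points. It still satisfies $|h-\id|\le\eps$.

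\emph{Types.} Keep those pairs in which one of the two daughters, or its excursion, has diameter at least $\eps$. This gives (iii). A Dobrushin daughter is at most three times as large as its excursion. So if one member of a kept pair is Dobrushin, its excursion is matched, and the other member is Dobrushin too. In the remaining pairs the color is determined by the side of the curve on which $\chi(0)$ lies. This side is given by the winding number of the curve closed up by $L$, which is the same for $\gamma$ and $\tilde\gamma$. This gives (ii).

Finally, apply (\ref{hold1}) to a map onto $\tilde V$ centered at a point of depth at least $\eps$. Since $|p-q|\ge r_0$, the preimages of $p$ and $q$ are at least $(c\eps^2r_0)^{2/\tau}$ apart. This gives (iv), with $K_0$ determined by $r_0$. \qed

\pf{ of Theorem~\ref{conf}} We work in the disc coordinates of $\varphi$. Given a small $\zeta$, choose $\zeta\gg\rho\gg\eps\gg\mu$. It suffices to match the loops within $\zeta$ with probability at least $1-\zeta$. Call a continuum cell \emph{large} if its $\rad$ is at least $\rho$. The parent of a large cell is large.

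By (\ref{drop}), the sum of $I(V)$ over the $n$th generation is a nonnegative supermartingale in $n$. So, outside an event of probability $C\zeta^2$, \emph{all} cells have $I(V)\le\zeta^{-2}$. Summing (\ref{drop}) over generations shows that the expected number of large blue or yellow cells is at most $C\rho^{-4}$. Each has at most $C\rho^{-2}$ large daughters. So, outside an event of probability $C\rho$, there are at most $N=\rho^{-7}$ large cells.

On these events, (\ref{hold2}) shows that cells that are not large have diameter at most $\zeta/10$. It also shows that every $\psi_V$ maps sets of diameter $\eps$ to sets of diameter at most $\theta:=\eps^{\tau/5}$. Note that $N\theta\le\rho/100$. (These bounds also show that the continuum loops form a collection.)

We perform the steps in the large cells one at a time, and maintain the following property. After $n$ steps, each large cell $\tilde V$ created so far has a lattice partner $V$ of the same type, with a conformal map $F:\tilde V\to V$ that respects marked points and satisfies
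\[
|F-\id|\le n\theta .
\]
Initially $\tilde V=V=\D$ and $F=\id$.

For the next step, let $\psi=\psi_{\tilde V}$, and use $\varphi\circ F\circ\psi$ as disc coordinates for the lattice cell. Since $\tilde V\supset B(\psi(0),\rho/4)$, we have $V\supset B(F(\psi(0)),\rho/8)$. By (B1), the new value of $\mu$ is at most $C\mu\rho^{-2}\ll\eps$. If the cell is Dobrushin, then in the coordinates of its parent its center has depth at least $\eps$, because $\theta<\rho/4$. By part (iv) of Lemma~\ref{step}, applied at the parent's step, its marked points are at least $\eps^{K_0}$ apart in the new coordinates.

So Lemma~\ref{step} applies. Let $\gamma,\tilde\gamma$ be the coupled curves. We use $F\circ\psi\circ\gamma$ as the lattice curve in $V$, and $\psi\circ\tilde\gamma$ as the continuum curve in $\tilde V$. Both have the correct conditional law. These curves, and their matched excursions, are within $(n+1)\theta$ of each other. To a matched pair of daughters we assign the map
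\[
F'=F\circ\psi\circ h\circ\psi^{-1},\qquad\text{so that}\qquad |F'-\id|\le n\theta+\theta .
\]
Unmatched daughters and their excursions have diameter at most $(2n+1)\theta<\rho/4$. In particular every large daughter is matched, and the property is maintained.

We abandon the coupling if a step fails or if one of the two bounds on the cells is violated. This has probability at most $C\zeta^2+C\rho+N\eps\le\zeta$. In every case we complete the two constructions independently in the remaining cells.

When the coupling succeeds, all remaining cells have diameter at most $\zeta/4$. A loop that is created inside such a cell, or from an unmatched excursion, has diameter at most $\zeta$. Every other loop begins with one of a matched pair of excursions. The two completions are either coupled curves, or lie in a matched pair of remaining cells. In both cases the two loops are within $\zeta$. \qed

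\pf{ of Theorem~\ref{eucl}} We show that $\dP(P_D^\delta,P_D^{\delta'})\le C\delta^c$ whenever $\delta/2\le\delta'\le\delta$. Summing over dyadic meshes then gives the limit $P_D$ and the rate. For a Jordan domain, $\varphi$ is uniformly continuous, so Theorem~\ref{conf} and Lemma~\ref{inner} identify the limit.

Apply Theorem~\ref{conf} and Lemma~\ref{inner} in the disc $2\D$. We obtain colorings of the two lattices whose interfaces in $2\D$ are matched within $\eta=C\delta^c$, with probability at least $1-\eta$. Let $\iota$ be the resulting correspondence between the points of matched interfaces. Let $\Gamma,\Gamma'$ be the loops that these colorings define in $D^\delta$ and $D^{\delta'}$. Choose powers of $\delta$ with
\[
\eps\gg\rho'\gg\rho\gg s\gg\vartheta\gg R\gg r\gg\eta .
\]
Call $x\in D$ \emph{deep} if $\dist(x,\partial D)\ge\rho$. Let $\varphi_z:\D\to D$ be conformal with $\varphi_z(0)=z$. The events excluded below, for both lattices, have total probability at most $\eps$.

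\emph{Step 1: every arc of a loop that has diameter at least $\eps/5$ contains a deep point.} Otherwise there is a yellow path in $D$ that stays within $2\rho$ of $\partial D$ and has endpoints $x,y$ with $|x-y|\ge\eps/10$. Consider the hyperbolic geodesic of $D$ from $x$ to $y$.

Suppose first that the geodesic stays within $\rho'$ of $\partial D$. By (B3), the path comes within $C\rho'$ of each of its points. So the path crosses $c\eps/\rho'$ disjoint annuli of a large fixed ratio, determined by $x$ and $y$. By RSW, the probability that this happens for some $x,y$ is at most $C\delta^{-4}2^{-c\eps/\rho'}$.

Suppose instead that the geodesic has a point at distance more than $\rho'$ from $\partial D$. Let $z$ be the nearest point of a grid of spacing $\rho'/1000$. In the coordinates $\varphi_z$, the path joins two nearly opposite points. By (B1) it stays within $C\sqrt{\rho/\rho'}$ of $\partial\D$, so it comes that close to an eighth root of unity. By Lemma~\ref{onearm}, the probability that this happens for some $z$ is at most $C\rho'^{-2}(\rho/\rho')^c$.

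\emph{Step 2.} Let $G$ be the set of points of a grid of spacing $\rho/100$ that are in $D$ and at distance at least $\rho/2$ from $\partial D$. We may assume that, \emph{if a loop comes within $\rho/50$ of $z\in G$, then all its deep points lie in $\varphi_z(B(0,1-s))$.} Indeed, otherwise there is $z'\in G$ with a yellow arm in $A(\varphi_z^{-1}(z');Cs,1/2)$. This has probability at most $C\rho^{-4}s^c$ in all.

\emph{Step 3: matching in the coordinates $\varphi_z$, for $z\in G$.} By Lemma~\ref{inner}, the components of $D^\delta$ and $D^{\delta'}$ containing $z$ coincide with $\D$ up to a displacement much smaller than $r$. Call a maximal arc of a loop that meets no boundary site a \emph{chord}, unless it is the whole loop. By Lemma~\ref{arms}(b) and (O), we may assume the following in both configurations.
\begin{itemize}
\item[($\alpha$)] An arc that meets no boundary site cannot extend to distance $R$ in both directions from a point within $2r$ of $\partial\D$.
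\item[($\beta$)] The endpoints of the chords of diameter at least $\vartheta/100$ are pairwise at least $10R$ apart.
\end{itemize}

By (B1) and (B2), $\iota$ moves the points of $B(0,1-r/2)$ by much less than $r$. Consider a chord of diameter at least $\vartheta/10$. By ($\alpha$), apart from end pieces of diameter at most $2R$, it is a single arc in $B(0,1-r)$ with both ends at distance $r$ from $\partial\D$. The image of this arc under $\iota$ meets no boundary site. By ($\alpha$) again, the image is a chord of the other configuration, up to end pieces of diameter at most $2R$. So these chords are matched within $3R$. By ($\beta$), the cyclic order of their endpoints is preserved. In the same way, a loop of diameter at least $\vartheta$ that meets no boundary site is mapped by $\iota$ to a loop of the other collection.

Call a matched pair of chords \emph{big} if one of them has diameter at least $\vartheta$. A loop that meets boundary sites visits them in cyclic order, has its yellow side inside, and surrounds no chord. Therefore two big chords lie on the same loop exactly when each is on the yellow side of the other and no chord separates them. A separating chord has diameter at least $\vartheta/10$, so it is matched. Hence this relation is the same in both configurations.

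Between consecutive big chords, a loop follows $\partial\D$ monotonically, with detours of diameter less than $\vartheta$. It follows that two loops containing the members of a big pair are within $C\vartheta$ of each other, and that their big chords correspond.

\emph{Step 4.} Let $\ell\in\Gamma$ have Euclidean diameter at least $\eps/5$. Take a deep point $x\in\ell$ and the nearest $z\in G$. Let $\ell'\in\Gamma'$ be the loop through $\iota(x)$. By Step~3, we can parametrize $\ell$ and $\ell'$ so that they stay within $C\vartheta$ in the coordinates $\varphi_z$.

We have $|\varphi_z'|\le C/s$ on $B(0,1-s/2)$. So, by Step~2, whenever one of the two loops is at a deep point, their Euclidean distance is at most $C\vartheta/s\le\eps/10$. By Step~1, starting from any time, such a time occurs no later than the moment when one of the two arcs traced reaches diameter $\eps/5$. Thus $\mathrm d(\ell,\ell')\le\eps$.

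By Step~2, every deep point of $\ell$ or $\ell'$ lies on the middle part of a big chord, or on a loop that meets no boundary site. So $\iota$, or its inverse, sends it to the other loop. Hence $\ell'$ does not depend on $x$, and the same procedure started from $\Gamma'$ gives the inverse correspondence. The collections are therefore within $\eps$. \qed

\pf{ of Corollary~\ref{plane}} Let $M$ be large. By RSW, with probability at least $1-CM^{-c}$ some interface in $A(0;\sqrt M,M/2)$ surrounds the inner disc. In that case the loops that intersect $B(0,\sqrt M)$ are the same in the plane as in the blue disc $M\D$. All other loops have spherical diameter at most $C/\sqrt M$. By Theorem~\ref{eucl} and scaling, the law of the loops in $M\D$ is within $CM\delta^c$ of a law that does not depend on $\delta$. Take $M=\delta^{-c/2}$. The laws at meshes $\delta$ and $\delta'\in[\delta/2,\delta]$ are then within a power of $\delta$, and we sum over dyadic meshes. \qed

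\pf{ of Corollary~\ref{sharp}} We use the ratio method of \cite{DGLZ}, with a coupling of the kind found in \cite{GPS,Cam}. Let $q(m,n)$ be the probability that a blue path of $\mathcal T$ joins $\overline{B(0,m)}$ to distance $n$ from the origin, so that $q(0,n)=\pi(n)$. For $m\le m'\le n/4$, $m'\ge1$ and $t\in[1,4]$, we claim that
\begin{equation}\label{ratio}
\Big|\frac{q(m,tn)}{q(m,n)}-\frac{q(m',tn)}{q(m',n)}\Big|\le C(m'/n)^c .
\end{equation}
Generate three configurations site by site from the same uniform variables. One is unconditioned, and the others are conditioned on the events defining $q(m,n)$ and $q(m',n)$. By Harris' inequality, a site that is blue in the first is blue in all three. Reveal the ball of radius $m'$, and then explore outward until a blue circuit of the first configuration surrounds it. With probability at least $1-C(m'/n)^c$ this happens inside $B(0,n/2)$. Outside the circuit, the two conditioned configurations then have the same law. This proves (\ref{ratio}). By RSW, the ratios are also bounded below.

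Let $p(u)$ be the $P_\D$-probability that no loop surrounds $\overline{B(0,u)}$. By duality and Theorem~\ref{eucl},
\begin{equation}\label{sand}
p(m/n-\eta)-\eta\le q(m,n)\le p(m/n+\eta)+\eta,\qquad\eta=Cn^{-c}.
\end{equation}
Let $n\to\infty$ in (\ref{ratio}), with $m/n$ and $m'/n$ fixed. We find that $p(u/t)/p(u)$ is within $Cu^c$ of a limit as $u\to0$. This holds first at continuity points, and then everywhere because $p$ is monotone. The limit is monotone and multiplicative in $t$, so it equals $t^{-\alpha}$ for some $\alpha$. Summing over dyadic scales gives $p(u)=A'u^\alpha(1+O(u^c))$ with $A'>0$.

Now take $m=0$ and $m'=n^{1-\kappa}$, with $\kappa>0$ small. Then (\ref{ratio}) and (\ref{sand}) give $\pi(tn)/\pi(n)=t^{-\alpha}(1+O(n^{-c}))$, uniformly in $t\in[1,4]$. Hence $\pi(n)=An^{-\alpha}(1+O(n^{-c}))$ with $A>0$. Finally, $\alpha=5/48$ by \cite{LSW1}. \qed

\pf{ of Theorem~\ref{lower}} Let $k=\lfloor c_1\sqrt{\log(1/\delta)}\rfloor$ and $w=c_2k\delta$, with $c_1,c_2$ small. Place at least $1/\delta$ disjoint squares of side $w$ in $B(0,1/2)$, and divide each into $k$ horizontal strips. On a much finer lattice, RSW shows that the strips of a given square are crossed in alternating colors with probability at least $e^{-Ck^2}\ge\sqrt\delta$. The squares are independent. Passing to the limit, with $P_\D$-probability at least $3/4$ some square is crossed from left to right by $k-1$ nonoverlapping arcs of loops.

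Any collection within $w/4$ of such a configuration has $k-1$ nonoverlapping arcs that cross the vertical midline of the square within distance $w/4$ of the square. At mesh $\delta$ there can be at most $C(w/\delta+1)<k-1$ such arcs. Hence $\dP\ge w/4$. \qed

\appendix
\refstepcounter{section}
\section*{Appendix \thesection: Rate of Convergence of the Exploration Path}\label{appA}

We prove (S$^+$). The route, from an observable to the driving function and then to the curve, is that of \cite{LSW2,BJK,JV,BR}. We give the details because we need the whole curve, and constants that depend on the domain only through $\mu$.

Consider a lattice domain whose boundary colors alternate at four midpoints. The interfaces link these points in one of two ways. If the points correspond to $X<W<Y$ and $\infty$ in $\mathbb H$, Cardy's formula for the probability that $W$ is linked to $Y$ is $\mathcal C\big(\frac{W-X}{Y-X}\big)$. Here $\mathcal C(0)=0$, $\mathcal C(1)=1$, and $\mathcal C'(\theta)$ is proportional to $(\theta(1-\theta))^{-2/3}$.

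\begin{lemma}\label{cardy}
If, in disc coordinates, the four points are at mutual distance at least a fixed $c_0>0$, then the link probability is within $C\mu^c$ of Cardy's formula, with $C=C(c_0)$.
\end{lemma}

\pf{} We use the observable of Khristoforov and Smirnov \cite{KhS}. Call the points $u_1,\dots,u_4$, with $u_1,u_2,u_3$ counterclockwise. For an edge midpoint $z$, choose uniformly a set of dual half-edges whose points of odd degree are $u_1,u_2,u_3$ and $z$. Let $H_j(z)$ be the probability that $z$ is linked to $u_j$, and put $F=\sum_{j=1}^3\omega^jH_j$, where $\omega=e^{2\pi i/3}$. For $z$ on the boundary, this is percolation with four changes of boundary color. Adding a dual path from $z$ to $z'$ modulo $2$ is a bijection between the configurations for $z$ and for $z'$.

Two properties are proved in \cite{KhS}, by arguments that do not depend on the slightly different boundary convention used there.
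\begin{itemize}
\item If $z_1,z_2,z_3$ are the midpoints of an interior triangle, in counterclockwise order, then $\sum_k\omega^kF(z_k)=0$. (One groups the configurations in triples that differ only inside the triangle.)
\item If $z,z'$ are at Euclidean distance $t$ from each other and at least $T$ from the boundary, then $|F(z)-F(z')|\le C(t/T)^c$. (The links can differ only if a second interface comes near $z$.)
\end{itemize}

Let $\mu\ll s$, and let $z$ be within $3s$ of the boundary in disc coordinates. Suppose that $z$ is within $\sqrt s$ of $u_k$, with $k\le3$. Add a short path from $z$ to $u_k$. The result is a percolation configuration with an even number of crossings of $A(u_k;2\sqrt s,c_0/2)$. By (O) and Lemma~\ref{onearm}, there are none with probability at least $1-Cs^c$, and then $z$ is linked to $u_k$.

Otherwise, add a short path from $z$ to a boundary midpoint $z'$ within $4s$. The number of crossings of $A(z';5s,\sqrt s/2)$ is then odd. It equals one with probability at least $1-Cs^c$, and then the links agree. So $|H_j(z)-H_j(z')|\le Cs^c$.

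On the arc $J_j$ opposite to $u_j$ we have $H_j=0$, and $\sum_j H_j=1$ everywhere. Hence $\operatorname{Re}(\omega^{-j}F)=-\frac12+O(s^c)$ within $3s$ of $J_j$.

Rescale so that $|\varphi'(0)|=1$, and interpolate $F$ affinely on each triangle. By the first property, the interpolation is holomorphic on each interior triangle. Its jump across an edge has mean zero. At distance at least $cs^2$ from the boundary, the jump is at most $s^{10}$, by the second property. Convolving with a smooth kernel of radius $s^3$ therefore changes $F$ by $O(s^c)$, and gives a function whose $\bar\partial$-derivative is $O(s^7)$. Now compose with $\varphi$, using (B1), and subtract the Cauchy transform of the $\bar\partial$-derivative. We obtain a holomorphic function $g$ on $|w|\le1-s$ with $g=F\circ\varphi+O(s^c)$.

Let $\Phi$ map $\D$ conformally onto the triangle with vertices $\omega^j$, sending $u_j$ to $\omega^j$. It is H\"older continuous, with constants that depend only on $c_0$. The bounded function $v=g-\Phi$ satisfies
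\begin{equation}\label{RH}
\operatorname{Re}(\omega^{-j}v)=O(s^c)\quad\text{within $3s$ of }J_j .
\end{equation}
Therefore $\operatorname{Re}(v^3)=O(s^c)$ on the whole circle $|w|=1-s$. By the Schwarz integral formula,
\[
|v^3-v(0)^3|\le\eta:=Cs^c\log(1/s)\qquad\text{on }|w|\le1-2s .
\]
If $|v(0)|^3$ exceeded a large multiple of $\eta$, then by connectedness $v/v(0)$ would be close to $1$ on this disc. That contradicts the three conditions (\ref{RH}). So $|v|\le C\eta^{1/3}$ there. Evaluating near $u_4$ gives $F(u_4)=\Phi(u_4)+O(s^c)$, which is Cardy's formula in Carleson's form. \qed

\begin{lemma}\label{driving}
Let $f$ map $(\mathbb H,0,\infty)$ conformally onto a Dobrushin lattice cell $(U,a,b)$, and let $W$ drive the preimage of the exploration path. If $\delta/|f'(i)|\ll\eta$, there is a coupling in which $\sup_{t\le1}|W_t-\sqrt6B_t|\le\eta$ with probability at least $1-\eta$.
\end{lemma}

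\pf{} Choose $\delta/|f'(i)|\ll r\ll\eta$, and run $N=\lceil8r^{-2}\rceil$ stages. A stage ends at the first edge midpoint at which its increments satisfy $\Delta t\ge r^2$ or $|\Delta W|\ge r$. Let $t_n$ be the end of stage $n$.

While $t\le C$ and $|W_t|\le C/r$, distortion estimates give $|(f\circ f_t)'(i)|\ge r^C|f'(i)|$. So the mesh remains negligible in the coordinates $f\circ f_t$ of the slit domain. By (B2) and induction, each stage has $\Delta t\le2r^2$, oscillation of $W$ at most $2r$, and a hull of radius $O(r)$. In particular the bounds on $t$ and $W_t$ hold throughout.

At time $t_n$, the rest of the path is the exploration path of a lattice cell $U_n$, which is a component of the unvisited part of $U$. By Lemma~\ref{inner}, the conformal coordinates of $U_n$ agree with those of the slit domain up to an error much smaller than $r^3$.

Fix $\theta\in\{1/2,1/3\}$. Choose boundary midpoints of $U_n$ whose coordinates are within $r^3$ of $-\theta$ and $1-\theta$, and reverse the boundary colors between each of them and $b$. This does not affect the next stage. So the link probability in $U_n$ is the conditional expectation of the link probability in $U_{n+1}$.

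The Loewner map of the stage is $z+2\Delta t/z+O(r^3)$ for $|z|\ge1/4$. Hence the new argument of $\mathcal C$ is
\[
\theta'=\theta+\Delta W+2\Delta t\Big(\frac1\theta-\frac1{1-\theta}\Big)+O(r^3).
\]
By Lemma~\ref{cardy}, $\E_n\mathcal C(\theta')=\mathcal C(\theta)+O(r^3)$, where $\E_n$ is the conditional expectation at time $t_n$. Since $\mathcal C''/\mathcal C'=-\frac23(\frac1\theta-\frac1{1-\theta})$, this reads
\[
\E_n\Delta W+\Big(\frac1\theta-\frac1{1-\theta}\Big)\E_n\Big[2\Delta t-\frac13\Delta W^2\Big]=O(r^3).
\]
The two values of $\theta$ give $\E_n\Delta W=O(r^3)$ and $\E_n[\Delta W^2-6\Delta t]=O(r^3)$.

Subtracting conditional means from $W_{t_n}$ gives a martingale $M_n=W_{t_n}+O(r)$ with increments $O(r)$. By Skorokhod embedding, $M_n=\sqrt6B_{s_n}$, where $\E_n\Delta s=\frac16\E_n\Delta M^2$ and $\E_n\Delta s^2\le Cr^4$. Up to an error $O(r)$, both $s_n-t_n$ and $\sum_{k\le n}\Delta W_k^2-6t_n$ are martingales of variance $O(r^2)$. By Doob's inequality, with probability at least $1-Cr$ both are at most $\sqrt r$ in absolute value for all $n\le N$.

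Each stage has $\Delta t+\Delta W^2\ge r^2$, so then $t_N\ge1$. The modulus of continuity of $B$ now gives $\sup_{t\le1}|W_t-\sqrt6B_t|\le r^{1/5}$ with probability at least $1-Cr$. \qed

\pf{ of (S$^+$)} Choose $\eta\gg\lambda\gg R\gg r\gg y\gg\eta'\gg\mu$. Identify $\mathbb H$ with $\D$ by $m(z)=(z-i\lambda)/(z+i\lambda)$, and note that $|m'|\le2/\lambda$. Parametrize both curves by capacity. Couple them by Lemma~\ref{driving} with accuracy $\eta'$, using tildes for $SLE_6$.

By time $1$ both hulls have radius at least $1$, so both curves have come within $2\lambda$ of $b=1$. By (R4), they stay within $\eta/2$ of $b$ from then on, outside an event of probability $\eta/2$.

Let $t\le1$. Outside an event of probability $C\lambda$, (L2) holds, (R2) holds for $(r,R)$, and the $SLE_6$ hull at time $1$ has radius at most $1/\lambda$. By (L2), the point $\tilde f_t(iy)$ is within $Cy^c$ of the tip. By (L1) and Cauchy's estimate, $f_t(iy)$ is within $Cy^c$ of the same point, and $y|f_t'(iy)|\le Cy^c$.

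By (B1) and (B3), some crosscut through $f_t(iy)$ of diameter at most $Cy^c$ separates the lattice tip from $\infty$. Its image in $\D$ has diameter at most $r$, lies within $r$ of $\tilde\gamma(t)$, and is at distance at least $c\lambda^2>R$ from $b$. By (R2), $|\gamma(t)-\tilde\gamma(t)|\le R+2r\le\eta$. \qed

\refstepcounter{section}
\section*{Appendix \thesection: Estimates for Conformal Maps}\label{appB}

Let $\varphi:\D\to D$ be conformal. We use three classical facts \cite{La,Po}.
\begin{itemize}
\item[(B1)] (Koebe) The distance from $\varphi(w)$ to $\partial D$ is comparable to $(1-|w|)|\varphi'(w)|$. The ratio $|\varphi'(w)/\varphi'(0)|$ lies between $c(1-|w|)$ and $C(1-|w|)^{-3}$.
\item[(B2)] (Beurling) A path $\beta$ in $D$ satisfies $\diam\varphi^{-1}(\beta)\le C(\diam\beta/|\varphi'(0)|)^{1/2}$.
\item[(B3)] Through each point $z$ of a hyperbolic geodesic of $D$ there is a crosscut of length at most $C\dist(z,\partial D)$ that separates the two halves of the geodesic. (Apply \cite[Corollary~4.18]{Po} on each side.)
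\end{itemize}

The next lemma is a quantitative form of Rad\'o's theorem, in the spirit of Warschawski \cite{Wa}.

\begin{lemma}\label{rado}
Fix $\alpha\in(0,1]$. Let $\chi:\D\to\tilde V\subset\D$ be conformal, with $|\chi'(0)|\ge\rho$ and $|\chi(w)-\chi(w')|\le|w-w'|^\alpha/\rho$. Let $V\subset\D$ be a simply connected domain such that:
\begin{itemize}
\item[(i)] $V$ contains the component of $\chi(0)$ in $\{z\in\tilde V:\dist(z,\partial\tilde V)>\eta\}$;
\item[(ii)] every point of $\partial\tilde V$ is within $\eta$ of $\mathbb C\setminus V$;
\item[(iii)] every crosscut of $V$ of diameter at most $r$ cuts off a part of diameter at most $R$.
\end{itemize}
If $\eta\ll r\le R\le\rho/100$, there is a conformal map $h:\tilde V\to V$ with $|h-\id|\le2R$.
\end{lemma}

\pf{} Choose $r\gg u\gg s\gg\eta$. Let $\psi:\D\to V$ be conformal with $\psi(0)=\chi(0)$ and $\psi'(0)/\chi'(0)>0$. By (i) and (B1), the map $k(w)=\psi^{-1}(\chi((1-s)w))$ is defined on $\overline\D$, and $|\psi'(0)|\ge\rho/2$. By (ii) and (B1), $|k|\ge1-Cs^{\alpha/2}/\rho$ on $\partial\D$.

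So $\log(k(w)/w)$ has a small real part, and it is real at $0$. It follows that $|k(w)-w|\le Cs^{\alpha/2}/(\rho u)$ for $|w|\le1-u$. By Cauchy's estimate for $\psi'$, we get $|\psi-\chi|\le u$ on this disc.

For $|w|=1-u$, the point $\psi(w)$ is within $u+u^\alpha/\rho+\eta$ of $\partial V$. By (B3), a crosscut through it of diameter at most $r$ separates $\psi(0)$ from the image of the rest of the radius. The part containing $\psi(0)$ has diameter larger than $R$. By (iii), the other part has diameter at most $R$. Thus $|\psi-\chi|\le2R$ everywhere, and we take $h=\psi\circ\chi^{-1}$. \qed

\begin{lemma}\label{inner}
Let $\varphi:\D\to D$ be conformal, with $D$ bounded and $\mu$ small. Remove from $D$ any family of closed triangles that intersect $\partial D$, and let $U$ be the remaining component that contains $\varphi(0)$. There is a conformal map $\varphi_U:\D\to U$ with $|\varphi^{-1}\circ\varphi_U-\id|\le C\mu^c$. The preimages of the other components have diameter at most $C\sqrt\mu$.
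\end{lemma}

\pf{} Let $V=\varphi^{-1}(U)$ and $\eta=C\sqrt\mu$. By (B2), $V$ contains $B(0,1-\eta)$. Also, each point of $\partial V$ is joined to $\partial\D$ by a path of diameter at most $\eta$ that avoids all the components.

Let $r\ge\eta$, and extend a crosscut of $V$ of diameter at most $r$ by two such paths. The resulting set cuts off a region of diameter at most $Cr$, which contains one of the two parts of $V$. So Lemma~\ref{rado} applies with $\chi=\id$ and $R=Cr$, where $r$ is a small power of $\eta$.

For the last claim, follow each radius until it leaves $V$, and continue along one of the short paths. These curves avoid the other components, and confine each of them to a set of diameter at most $C\eta$. \qed

\end{document}
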